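# ÉTALE COHOMOLOGICAL DIMENSION AND RECURSIVELY ENUMERABLE SETS OF PRIMES

Claude

*Autonomous unpublished manuscript*

**Résumé.** À une constante additive près, les fonctions $\ell\mapsto\mathrm{cd}_\ell(X)$, où $X$ est une variété sur un corps algébriquement clos, sont exactement les fonctions bornées et semi-calculables inférieurement. Aucun algorithme ne calcule $\mathrm{cd}_\ell$ à $\ell$ fixé, ni ne décide de la nullité de $\mathrm H^i(X,\mathbb F_p)$ pour $X$ lisse en caractéristique $p$.

**Abstract.** We determine how the étale $\ell$-cohomological dimension of a variety over an algebraically closed field can depend on $\ell$. Up to an additive constant, the functions $\ell\mapsto\mathrm{cd}_\ell(X)$ are exactly the bounded lower semicomputable ones. In particular, every recursively enumerable set of primes is the set where the cohomological dimension of some smooth variety jumps. We also show that no algorithm computes $\mathrm{cd}_\ell$ for fixed $\ell$, and that the vanishing of $\mathrm H^i(X,\mathbb F_p)$ is undecidable for smooth $X$ in characteristic $p$. The first part attaches to a pair of finite complexes a smooth variety whose cohomological dimension is governed by the twisted homology of the pair. The second part builds pairs from counter machines. The third combines the two.

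## Contents

- Introduction
- I. Étale cohomology: 1. The variety attached to a pair; 2. Cohomology with supports; 3. The cohomological dimension
- II. Counter machines and finite quotients: 4. A ring; 5. A group and a second ring; 6. Pairs of complexes
- III. Computability: 7. Proofs of 0.1–0.3; 8. The case $\ell=p$; 9. Questions

## Introduction

Let $k$ be an algebraically closed field. A *variety* is a nonempty separated $k$-scheme of finite type. For a prime $\ell$ invertible in $k$, we write $\mathrm{cd}_\ell(X)$ for the largest $i$ such that $\mathrm H^i(X,\mathscr F)\neq0$ for some $\ell$-torsion étale sheaf $\mathscr F$. It suffices to consider constructible $\mathbb F_\ell$-sheaves. Our main result is the following.

**0.1. Theorem.** *Let $f$ be a function from the set of primes invertible in $k$ to $\mathbb N$. The following are equivalent.*

1. *There are a variety $X$ and an integer $c$ such that $\mathrm{cd}_\ell(X)=c+f(\ell)$ for every $\ell$.*
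2. *The same holds with $X$ smooth, connected and quasi-affine.*
3. *The function $f$ is bounded, and each set $\{\ell: f(\ell)\ge i\}$ is recursively enumerable.*

The implication (1)⇒(3) is a consequence of the computability of étale cohomology modulo $\ell$ ([Madore and Orgogozo 2015, théorème 0.1]). The converse says that this is the only constraint on a bounded function.

**0.2. Corollary.** *For every recursively enumerable set $S$ of primes, there is a smooth, geometrically connected, quasi-affine $X$ of dimension $62$ over $\mathbb Q$ such that*
$$\mathrm{cd}_\ell(X_{\overline{\mathbb Q}})=\begin{cases}121&\text{if }\ell\in S,\\ 120&\text{if }\ell\notin S.\end{cases}$$

In characteristic zero, the Betti numbers modulo $\ell$ of a variety are constant for large $\ell$. By contrast, the cohomological dimension of a single variety can single out the Mersenne primes, or the twin primes, or be a non-computable function of $\ell$.

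One can also fix $\ell$ and vary $X$, given by equations.

**0.3. Theorem.** *Let $k=\overline{\mathbb Q}$ or $\overline{\mathbb F}_p$, let $\ell$ be invertible in $k$, and let $n\ge22$. No algorithm decides whether a smooth connected quasi-affine variety $X$ of dimension $n$ satisfies $\mathrm{cd}_\ell(X)=2n-2$.*

The same construction shows that the invertibility of $\ell$ cannot be dropped from the theorem of Madore and Orgogozo.

**0.4. Theorem.** *No algorithm decides, given a smooth quasi-affine variety $X$ over $\overline{\mathbb F}_p$ and an integer $i$, whether $\mathrm H^i(X,\mathbb F_p)=0$.*

**0.5. Earlier work.** For the complement of a closed subset in a smooth ambient variety, cohomological dimension has long been related to the topology of that subset. See [Hartshorne 1968] and [Ogus 1973] for coherent sheaves, and [Lyubeznik 1993] for étale sheaves. The two dimensions are compared in [Varbaro 2012] and, for subspace arrangements, in [Tsakiris and Varbaro 2026]. The local cohomological dimension of an ideal in a polynomial ring of characteristic zero is computable ([Walther 1999]).

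Unions of linear spaces with prescribed fundamental group appear in [Simpson 2011] and [Kapovich and Kollár 2014]. The latter also realizes every finitely presented group on the link of an isolated complex singularity. Section 1 is an elementary substitute for that construction, valid in every characteristic and modelled on the torsor of [Jouanolou 1973]. The idea of detecting the halting of a machine in finite quotients of a group comes from [Slobodskoi 1981]. We use two results of group theory, from [Krstić and McCool 1999] and [Bridson and Wilton 2015]; they are stated in 5.1 and 7.3.

**0.6. Strategy.** We realize a pair $(K,K')$ of finite complexes by unions of linear spaces $E'\subset E$. We embed $E$ as the exceptional set of a smooth variety $Y$, and let $U$ be the complement of $E$ in a suitable neighbourhood of $E\smallsetminus E'$.

By a Lefschetz argument, *every* sheaf on $Y$ gives rise to local systems on $K$. This bounds $\mathrm{cd}_\ell(U)$ from above. Since $E$ can be contracted, every finite local system on $K$ is a summand of one obtained in this way, and the bound is attained. It then remains to solve a problem about finite quotients of finitely presented rings.

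**0.7. Leitfaden.** Parts I and II are independent. Section 7 uses only their conclusions, 3.2 and 6.2. The coherent case of Section 2 serves only in Section 8.

# I. Étale cohomology

## 1. The variety attached to a pair

**1.1. Data.** Let $K$ be a finite simplicial complex of dimension at most $d$, and let $K'\subsetneq K$ be a subcomplex. Faces are nonempty. Fix an integer $b\ge1$, put
$$e=(d+1)(b+1)-1,\qquad N=2e+1,$$
and fix an integer
$$n\ \ge\ 2N=4(d+1)(b+1)-2.$$

**1.2. Linear spaces.** Attach to each vertex of $K$ a set of $b+1$ points on the rational normal curve in $\mathbb P^N$, these sets being pairwise disjoint. For a face $\sigma$, let $A_\sigma$ be the span of the points attached to its vertices.

Two faces involve at most $N+1$ points, and these are linearly independent. Therefore
$$b\le\dim A_\sigma\le e,\qquad A_\sigma\cap A_\tau=A_{\sigma\cap\tau},$$
where $A_\varnothing=\varnothing$. Put $E=\bigcup_{\sigma\in K}A_\sigma$ and $E'=\bigcup_{\sigma\in K'}A_\sigma$.

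Taking general elements of large degree in the ideals of $E$ and $E'$, we find:

- forms $f_0,\dots,f_N$ of a common degree $\delta$ whose zero set is $E$;
- forms $g_0,\dots,g_e$ of positive degree whose zero set in $E$ is $E'$.

**1.3. A contraction.** Let $W$ be the total space of $\mathscr O(-1)^{n+1}$ on $\mathbb P^N$. Its points are the classes $(x,t)\sim(\lambda x,\lambda^{-1}t)$, with $x=(x_0,\dots,x_N)\neq0$ and $t=(t_0,\dots,t_n)$. Define $Y\subset W$ by
$$f_i(x)=\sum_{a=0}^N t_{i+a}\,x_a^{\delta+1}\qquad(0\le i\le N).$$

This linear system in $t$ has rank $N+1$ everywhere. Indeed, if $a$ is the least index with $x_a\ne0$, the columns $a,\dots,a+N$ form an invertible triangular matrix. So the projection $\pi:Y\to\mathbb P^N$ is a torsor under a vector bundle of rank $n-N$. In particular $\pi$ is affine, and $Y$ is smooth and connected of dimension $n$. Over $E$ the torsor has the section $t=0$, by which we regard $E$ as a closed subset of $Y$.

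The functions $t_jx_a$ define a morphism $\kappa$ from $Y$ to an affine space $\mathbb A$. It is proper, because $W$ is closed in $\mathbb P^N\times\mathbb A$. Its fibre over $0$ is $E$ as a set, and it is a closed immersion over $\mathbb A\smallsetminus\{0\}$. Hence $Y\smallsetminus E$ is quasi-affine.

**1.4. Definition.** Put
$$Y^\circ=\bigcup_{i=0}^e\pi^{-1}\{g_i\neq0\},\qquad U=Y^\circ\smallsetminus E.$$

Thus $Y^\circ$ is a union of $e+1$ affine open sets, and $Y^\circ\cap E=E\smallsetminus E'$. The variety $U$ is smooth, connected and quasi-affine of dimension $n$.

All choices can be made over any infinite subfield of $k$. The conditions on the $f_i$ and $g_i$ are algorithmically testable. So over $\overline{\mathbb Q}$ or $\overline{\mathbb F}_p$, equations for $U$ can be computed from the data 1.1.

## 2. Cohomology with supports

**2.1. Notation.** We treat two cases together.

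- *Étale case:* $\mathscr F$ is a constructible $\mathbb F_\ell$-sheaf on $Y$, with $\ell$ invertible in $k$. We put $\nu=n$.
- *Coherent case:* $\mathscr F$ is a quasi-coherent sheaf on $Y$, with the Zariski topology. We put $\nu=0$.

On an affine open set, $\mathscr F$ has no cohomology above degree $\nu$, by the theorems of Artin ([SGA 4, XIV.3.2]) and Serre. By Mayer–Vietoris, on a union of $r$ affine open sets it has none above degree $\nu+r-1$.

For closed subsets $B\subset A$ of $Y$, put
$$T_i(A,B)=\mathrm H^{\nu+n-i}_{A\smallsetminus B}(Y\smallsetminus B,\mathscr F),\qquad T_i(A)=T_i(A,\varnothing).$$
In the étale case these groups are finite ([SGA 4½, Th. finitude]). There are exact sequences
$$T_{i+1}(A,B)\to T_i(B)\to T_i(A)\to T_i(A,B).$$

The cohomology of $Y^\circ$ vanishes above degree $\nu+e$, and $n-1-b>e$. Excision and the localization sequence therefore give
$$\mathrm H^{\nu+n-1-i}(U,\mathscr F)\simeq T_i(E,E')\qquad\text{for all integers } i\le b.\tag{2.1.1}$$

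**2.2. Lemma.** *Let $B\subset A$ be linear subspaces of $\mathbb P^N$ contained in $E$. Then $T_i(A,B)=0$ for $i\le\dim B$, where $\dim\varnothing=-1$.*

*Proof.* Put $a=\dim A$ and $\beta=\dim B$. Choose linear forms $\lambda_1,\dots,\lambda_{a-\beta}$ cutting out $B$ in $A$. The open sets $Y_j=\pi^{-1}\{\lambda_j\ne0\}$ are affine, and their union meets $A$ in $A\smallsetminus B$. By excision we may compute on this union.

The variety $\pi^{-1}(A)$ is a vector bundle of rank $n-N$ with zero section $A$. It is trivial over the affine space $A\cap\{\lambda_j\neq0\}$, by the Quillen–Suslin theorem. Hence $A\cap Y_j$ is cut out in $Y_j$ by $(N-a)+(n-N)=n-a$ functions.

If $V$ is an intersection of some of the $Y_j$, then $V$ is affine and $V\smallsetminus A$ is a union of $n-a$ affine open sets. So $\mathrm H^m_{A\cap V}(V,\mathscr F)=0$ for $m>\nu+n-a$. By Mayer–Vietoris, the cohomology of $\bigcup Y_j$ with supports in $A\smallsetminus B$ vanishes in degrees
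$$m>(\nu+n-a)+(a-\beta-1)=\nu+n-\beta-1.\qquad\square$$

**2.3. Coefficient systems.** Let $M$ be a covariant functor from the poset of faces of $K$ to abelian groups. We write $\mathrm H_*(K,K';M)$ for the homology of the complex whose term of degree $s$ is
$$\bigoplus_{\sigma_0\subsetneq\dots\subsetneq\sigma_s,\ \ \sigma_s\notin K'}M(\sigma_0),$$
the differential being the alternating sum of the omissions. If all the arrows of $M$ are bijective, $M$ is a *local system*. We then recover the usual relative homology, computed on the barycentric subdivision.

**2.4. Proposition.** *Let $M_q$ be the functor $\sigma\mapsto T_q(A_\sigma)$.*

1. *It is zero for $q<0$, and it is a local system for $q<b$.*
2. *If $K'$ meets every component of $K$, then $\mathrm H_0(K,K';M_b)=0$.*
3. *There is a spectral sequence $\mathrm E^2_{s,q}=\mathrm H_s(K,K';M_q)\Rightarrow T_{s+q}(E,E')$.*

*Proof.* Since $\dim A_\sigma\ge b$, Lemma 2.2 gives (1). It also shows that the arrows of $M_b$ are surjective. So the image of $M_b(\sigma)$ in $\mathrm H_0(K,K';M_b)$ depends only on the component containing $\sigma$. This image is zero for $\sigma\in K'$, which proves (2).

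For (3), write $\mathbb Z_A$ for the direct image on $Y$ of the constant sheaf of a closed subset $A$. Consider the complex of sheaves
$$C^s(K)=\bigoplus_{\sigma_0\subsetneq\dots\subsetneq\sigma_s}\mathbb Z_{A_{\sigma_0}}.$$
Its stalk at a point $y$ of $E$ is the cochain complex of the poset $\{\sigma:y\in A_\sigma\}$. By 1.2 this poset has a least element. Thus $C^\bullet(K)$ resolves $\mathbb Z_E$.

The same holds for $K'$. The kernel of the surjection $C^\bullet(K)\to C^\bullet(K')$ therefore resolves $\ker(\mathbb Z_E\to\mathbb Z_{E'})$. Applying $\mathrm{RHom}(-,\mathscr F)$ to this finite resolution gives a spectral sequence abutting to $T_*(E,E')$. The rows of its first page are the complexes of 2.3 for the functors $M_q$. $\square$

## 3. The cohomological dimension

**3.1. Definition.** Let $\mu_\ell(K,K')$ be the least $i$ such that $\mathrm H_i(K,K';M)\ne0$ for some local system $M$ of *finite-dimensional* $\mathbb F_\ell$-vector spaces. It is $\infty$ if there is no such $i$.

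This is a homotopy invariant of the pair. By duality, one may use cohomology instead of homology.

**3.2. Theorem.** *Let $U$ be as in 1.4, let $\ell$ be invertible in $k$, and put $\mu=\mu_\ell(K,K')$. If $\mu\le b$, then*
$$\mathrm{cd}_\ell(U)=2n-1-\mu.$$
*If $\mu>b$, then $\mathrm{cd}_\ell(U)\le2n-2-b$.*

The contraction $\kappa$ enters through the next lemma, in which $\ell$ may be any prime.

**3.3. Lemma.** *Let $M$ be a local system of finite-dimensional $\mathbb F_\ell$-vector spaces on $K$. There exist:*

- *an affine étale morphism $u:Y'\to Y$ that is an isomorphism over $E$;*
- *a locally constant sheaf $\mathscr L$ on $Y'$ whose restriction to each $A_\sigma$ is constant with value $M(\sigma)$, compatibly with inclusions of faces.*

*Proof.* Let $\mathscr M$ be the kernel of the difference map of sheaves on $E$
$$\bigoplus_\sigma M(\sigma)_{A_\sigma}\longrightarrow\bigoplus_{\sigma\subsetneq\tau}M(\tau)_{A_\sigma}.$$
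Let $y\in E$, and let $\sigma_y$ be the least face $\sigma$ with $y\in A_\sigma$. On the complement of the $A_\sigma$ that miss $y$, only faces containing $\sigma_y$ contribute. The functor $M$ is constant on those faces. Hence $\mathscr M$ is locally constant, and it has the required restrictions.

The morphism $\kappa$ is proper. Over the henselization of $\mathbb A$ at $0$, finite étale covers of $Y$ are therefore equivalent to finite étale covers of $E$ ([SGA 4, XII.5.9 bis]). By passage to the limit, $\mathscr M$ extends to $Y'=Y\times_{\mathbb A}\mathbb A'$, for some affine étale neighbourhood $\mathbb A'\to\mathbb A$ having a single point over $0$. $\square$

**3.4. Proof of 3.2.** *Upper bound.* Every constructible sheaf on $U$ is the restriction of a constructible sheaf $\mathscr F$ on $Y$. By 2.4 (1) and the definition of $\mu$,
$$\mathrm E^2_{s,q}=0\qquad\text{for } s<\mu,\ q<b.\tag{3.4.1}$$
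If $\mu\ge1$, then $K'$ meets every component of $K$, so that $\mathrm E^2_{0,b}=0$ as well. Hence $T_i(E,E')=0$ whenever $i<\mu$ and $i\le b$. By (2.1.1),
$$\mathrm{cd}_\ell(U)\le 2n-1-\min(\mu,b+1).$$

*Lower bound.* Suppose $\mu\le b$, and choose $M$ with $\mathrm H_\mu(K,K';M)\neq0$. Take $u$ and $\mathscr L$ as in 3.3, and put $\mathscr F=u_!\mathscr L$.

Since $u$ is étale and separated, the diagonal of $Y'\times_YY'$ is open and closed. So $\mathscr L$ is a direct summand of $u^\star\mathscr F$. By excision, $M_0(\sigma)=\mathrm H^{2n}_{A_\sigma}(Y',u^\star\mathscr F)$. This group has the direct summand
$$\mathrm H^{2n}_{A_\sigma}(Y',\mathscr L)\simeq\mathrm H^0(A_\sigma,\mathscr L^\vee)^\vee=M(\sigma).$$
Here we have trivialized the Tate twist and used Poincaré duality: $Y'$ is smooth and $A_\sigma$ is proper. These identifications are functorial in $\sigma$. Thus $M$ is a direct summand of $M_0$, and $\mathrm E^2_{\mu,0}\neq0$.

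No nonzero differential arrives at this term. Those leaving it have targets of bidegree $(\mu-r,r-1)$ with $2\le r\le\mu$, and these vanish by (3.4.1). So $T_\mu(E,E')\ne0$, that is, $\mathrm H^{2n-1-\mu}(U,\mathscr F)\neq0$. $\square$

# II. Counter machines and finite quotients

Rings are associative and unital, but not necessarily commutative. In Sections 4 and 5 we fix a recursively enumerable set $S$ of primes.

## 4. A ring

**4.1. Machines.** Our machines have counters $c_1,\dots,c_m\in\mathbb N$ and finitely many states, and their behaviour depends on a prime $\ell$. Each non-halting state $q$ carries one instruction, of one of three kinds:

- **(inc)** add $1$ to $c_i$ and go to $q'$;
- **(dec)** if $c_i=0$ go to $q'$; otherwise subtract $1$ from $c_i$ and go to $q''$;
- **(div)** if $\ell$ divides $c_1$ go to $q'$; otherwise go to $q''$.

The run starts in a state $q_0$ with all counters zero.

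There is such a machine, independent of $\ell$, whose counters stay bounded if and only if $\ell\in S$. It first increments $c_1$ until the test (div) succeeds, so that $c_1=\ell$. It then runs an ordinary counter machine that halts exactly on the inputs in $S$ ([Minsky 1967]). An additional counter, incremented between consecutive steps, makes every infinite run unbounded. We fix this machine.

**4.2. Definition.** Let $R$ be the ring generated by $\varepsilon,h,h'$, by elements $x_i^{\pm1},z_i$ for $1\le i\le m$, and by one element $r_q$ for each state, subject to the following finitely many relations.

**(R1)** The $x_i$ commute with each other, $z_i$ commutes with $x_j$ for $j\ne i$, and $h$ commutes with $x_j$ for $j\ne1$. Moreover
$$hx_1=x_1(h+1),\qquad hh'=h'h,\qquad h^2h'=h.$$

**(R2)** $\varepsilon^2=\varepsilon$, $\ z_i\varepsilon=\varepsilon$ and $h\varepsilon=0$.

**(R3)** $r_{q_0}\varepsilon=\varepsilon$.

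**(R4)** Write $[a:q\to q']$ for the relation $r_{q'}ar_q=ar_q$. According to the instruction at $q$, we impose:

- (inc): $[x_i:q\to q']$ and $z_ix_ir_q=0$;
- (dec): $[z_i:q\to q']$ and $[x_i^{-1}(1-z_i):q\to q'']$;
- (div): $[1-hh':q\to q']$ and $[hh':q\to q'']$.

**4.3. Proposition.** *There is a finite $R$-module, killed by $\ell$ but not by $\varepsilon$, if and only if $\ell\in S$.*

*Proof.* Suppose $\ell\in S$. Choose a multiple $D$ of $\ell$ larger than every counter value in the run. Let $V$ be the $\mathbb F_\ell$-vector space with basis $(v_c)$, $c\in(\mathbb Z/D)^m$. Let $x_i$ add $1$ to $c_i$. The other generators act diagonally:

- $z_i$ projects onto the $v_c$ with $c_i=0$, and $\varepsilon$ projects onto $v_0$;
- $h$ multiplies $v_c$ by $c_1\bmod\ell$;
- $h'$ multiplies $v_c$ by the inverse of this scalar, or by $0$ if it vanishes;
- $r_q$ projects onto the $v_c$ such that the configuration $(q,c)$ occurs in the run.

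The relations hold. For $z_ix_ir_q=0$, one uses that no counter reaches $D$.

Conversely, let $V$ be such a module. Choose $v\ne0$ with $\varepsilon v=v$, and put $v_c=x_1^{c_1}\cdots x_m^{c_m}v$ for $c\in\mathbb N^m$. Then $hv_c=c_1v_c$. By (R1), $hh'v_c$ equals $0$ if $\ell\mid c_1$, and equals $v_c$ otherwise.

We claim that every configuration $(q,c)$ of the run satisfies
$$r_qv_c=v_c,\qquad z_ix_i^av=0\quad\text{for all } i\text{ and }1\le a\le c_i.\tag{4.3.1}$$
At the start this is (R3). Suppose it holds for $(q,c)$. Then $z_iv_c$ equals $v_c$ if $c_i=0$, and equals $0$ otherwise. So the bracketed relation of (R4) for the branch taken gives the first condition for the next configuration. The second condition needs checking only after an increment of $c_i$. In that case
$$0=z_ix_ir_qv_c=\Big(\prod_{j\ne i}x_j^{c_j}\Big)z_ix_i^{c_i+1}v,$$
and the $x_j$ are invertible. This proves the claim.

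If $c_i$ were unbounded, we would have $z_ix_i^av=0$ for all $a\ge1$. But $x_i$ has finite order on $V$, and $z_iv=v\neq0$. So the counters stay bounded and $\ell\in S$. $\square$

## 5. A group and a second ring

The condition $\varepsilon\ne0$ is not a relation. We remove it by passing through a group.

**5.1.** The Steinberg group $\mathrm{St}_4(R)$ has generators $s_{ij}(a)$, for $1\le i\ne j\le4$ and $a\in R$. Its relations say that each $s_{ij}$ is additive, that $s_{ij}(a)$ and $s_{kl}(a')$ commute if $j\neq k$ and $i\neq l$, and that
$$[s_{ij}(a),s_{jk}(a')]=s_{ik}(aa')\qquad(i,j,k\text{ distinct}).$$
By [Krstić and McCool 1999], *if $R$ is a finitely presented ring, then $\mathrm{St}_4(R)$ is a finitely presented group.*

Let $\varphi$ be a homomorphism from $\mathrm{St}_4(R)$ to any group, and put $J_{ij}=\ker(\varphi\circ s_{ij})$. The last relation gives $J_{ij}R\subset J_{ik}$ and $RJ_{jk}\subset J_{ik}$. Hence the $J_{ij}$ all coincide and form a two-sided ideal, which we denote by $J_\varphi$.

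Put $G=\mathrm{St}_4(R)$ and $w=s_{12}(\varepsilon)$.

**5.2. Lemma.** *A prime $\ell$ divides the order of $w$ in some finite quotient of $G$ if and only if $\ell\in S$.*

*Proof.* If $\ell\in S$, take $V$ as in 4.3. The group $G$ acts on $V^4$ by elementary matrices, and $w$ acts with order $\ell$.

Conversely, suppose that $\varphi$ has finite image and that $\ell$ divides the order of $\varphi(w)$. The ring $R/J_\varphi$ is finite, and $\ell$ divides the additive order of $\varepsilon$ in it. So $\varepsilon$ is nonzero in the $\ell$-primary factor of this ring. As $\ell$ is nilpotent in that factor and $\varepsilon$ is idempotent, $\varepsilon$ stays nonzero modulo $\ell$. Now apply 4.3 to the module $R/(J_\varphi+\ell R)$. $\square$

**5.3.** Let $H$ be the free product of $G$ with a free group on two letters $\alpha,\alpha'$. Put $y=\alpha+\alpha'\in\mathbb Z[H]$, and
$$\Lambda=\mathbb Z[H]\big/(wyw^{-1}-y-1).$$

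**5.4. Proposition.** *The ring $\Lambda$ has a nonzero finite quotient ring killed by $\ell$ if and only if $\ell\in S$.*

*Proof.* In such a quotient, $G$ has finite image. If $w$ has order $a$ there, then $y=w^ayw^{-a}=y+a$. So $\ell\mid a$, and $\ell\in S$ by 5.2.

Conversely, let $Q$ be a finite quotient of $G$ in which the order of $w$ is divisible by $\ell$. Working coset by coset, we find a function $\eta:Q\to\mathbb F_\ell$ with $\eta(w^{-1}g)=\eta(g)+1$ for all $g$. Let $G$ act on $\mathbb F_{\ell^2}[Q]$ by left translation. The diagonal operator $\eta$ satisfies $w\eta w^{-1}=\eta+1$.

Choose $\theta\in\mathbb F_{\ell^2}\smallsetminus\mathbb F_\ell$. Let $\alpha$ and $\alpha'$ act by the invertible operators $\theta$ and $\eta-\theta$. This defines an action of $\Lambda$, whose image is the required quotient. $\square$

## 6. Pairs of complexes

A finite CW pair is homotopy equivalent to a finite simplicial pair of no larger dimension. We may therefore work with CW pairs.

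**6.1. Proposition.** *For every recursively enumerable set $S$ of primes, there is a finite pair $(K,K')$ of dimension $3$ such that $\mu_\ell(K,K')=2$ for $\ell\in S$, and $\mu_\ell(K,K')=3$ for $\ell\notin S$.*

*Proof.* The finitely presented group $\Gamma=H\times H$ acts on $\mathbb Z[H]$ by $(g,g')\cdot a=gag'^{-1}$. The submodules are the two-sided ideals. This module is generated by $1$, with the relations $(g,g)\cdot1=1$ for $g$ in a finite generating set of $H$. One more relation gives $\Lambda$. So, as a left module,
$$\Lambda=\mathbb Z[\Gamma]\big/\big(\mathbb Z[\Gamma]\rho_1+\dots+\mathbb Z[\Gamma]\rho_r\big),\qquad r\ge2.$$

Let $K'$ be a finite connected $2$-complex with fundamental group $\Gamma$. Form $K$ from $K'\vee S^2$ by attaching $r$ cells of dimension $3$ along the classes $\rho_j\cdot[S^2]$. Then $\pi_1(K)=\Gamma$. The relative cellular chain complex of the universal cover is
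$$\mathbb Z[\Gamma]^r\longrightarrow\mathbb Z[\Gamma],\tag{6.1.1}$$
placed in degrees $3$ and $2$, with cokernel $\Lambda$.

Let $M$ be a finite $\mathbb F_\ell[\Gamma]$-module. Then $\mathrm H^*(K,K';M)$ is the cohomology of $M\to M^r$, placed in degrees $2$ and $3$. The group $\mathrm H^3$ is nonzero as soon as $M\ne0$, since $r\ge2$. Moreover $\mathrm H^2=\mathrm{Hom}_\Gamma(\Lambda,M)$. The quotient modules of $\Lambda$ are its quotient rings. By 5.4, $\mathrm H^2$ is therefore nonzero for some $M$ exactly when $\ell\in S$. $\square$

**6.2. Corollary.** *Let $S_1,\dots,S_m$ be recursively enumerable sets of primes, with $m\ge1$. There is a finite pair $(K,K')$ of dimension $3m$ such that, for every prime $\ell$,*
$$\mu_\ell(K,K')=3m-\#\{j:\ell\in S_j\}.$$

*Proof.* It suffices to show that $\mu_\ell$ is additive under the product of pairs,
$$(K_1,K_1')\times(K_2,K_2')=(K_1\times K_2,\ K_1'\times K_2\cup K_1\times K_2').$$
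Write $\mu_1,\mu_2$ for the invariants of the factors.

For a finite local system $M$ on the product, the Leray spectral sequence has terms $\mathrm H^s(K_1,K_1';\mathrm H^q(K_2,K_2';M))$. Their coefficients are again finite local systems. So these terms vanish unless $s\ge\mu_1$ and $q\ge\mu_2$. Conversely, by the Künneth formula, a suitable external product $M_1\boxtimes M_2$ has nonzero cohomology in degree $\mu_1+\mu_2$. $\square$

# III. Computability

## 7. Proofs of 0.1–0.3

**7.1. Necessity in 0.1.** We prove (1)⇒(3). Boundedness follows from $\mathrm{cd}_\ell(X)\le2\dim X$.

Every constructible $\mathbb F_\ell$-sheaf on $X$ is a quotient of $u_!\mathbb F_\ell$, for some étale $u:V\to X$ with $V$ affine ([SGA 4, IX.2.7]). Cohomology in degree $\mathrm{cd}_\ell(X)$ is right exact, so these sheaves suffice to detect $\mathrm{cd}_\ell(X)$. By Zariski's main theorem, $V$ is open in a scheme finite over $X$. Consequently, $\mathrm{cd}_\ell(X)\ge i$ if and only if
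$$\mathrm H^j(Z,Z';\mathbb F_\ell)\ne0$$
for some $j\ge i$, some finite $X$-scheme $Z$ and some closed $Z'\subset Z$.

The variety $X$ is defined over the algebraic closure $k_0$ of a finitely generated subfield of $k$, and $k_0$ is a computable field. A pair $(Z,Z')$ spreads out over a $k_0$-variety. By generic base change ([SGA 4½, Th. finitude, 1.9]), it has a specialization over $k_0$ with the same cohomology. So it suffices to consider pairs defined over $k_0$.

These pairs can be enumerated, since finiteness of a morphism is testable ([Madore and Orgogozo 2015, 14.6]). Théorème 0.1 of that paper gives an algorithm that computes, from $\ell$ and the equations, the groups $\mathrm H^j(-,\mathbb F_\ell)$ and the maps induced by morphisms. It therefore computes the dimension of $\mathrm H^j(Z,Z';\mathbb F_\ell)$. Hence $\{\ell:\mathrm{cd}_\ell(X)\ge i\}$ is recursively enumerable.

**7.2. Sufficiency in 0.1, and proof of 0.2.** The implication (2)⇒(1) is trivial. Assume (3), and let $m\ge1$ be a bound for $f$.

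Apply 6.2 to the sets $S_j=\{\ell:f(\ell)\ge j\}$, $1\le j\le m$. We get a pair with $\mu_\ell=3m-f(\ell)$. Let $U$ be the variety 1.4 attached to it, with $d=b=3m$ and $n=4(3m+1)^2-2$. The variety $U$ does not depend on $\ell$. By 3.2,
$$\mathrm{cd}_\ell(U)=(2n-1-3m)+f(\ell)$$
for every $\ell$ invertible in $k$. This proves (2).

For 0.2, let $f$ be the indicator function of $S$, and make the choices of Section 1 over $\mathbb Q$. Then $m=1$, $n=62$ and $2n-1-3m=120$. $\square$

**7.3. Proof of 0.3.** By [Bridson and Wilton 2015, Theorem A], *no algorithm decides whether a finitely presented group has a nontrivial finite quotient.*

From a finite presentation of a group $\Pi$, construct a finite connected simplicial $2$-complex $K$ with fundamental group $\Pi$. Let $K'$ be a vertex. Then $\mu_\ell\ge1$, and for each local system $M$ there is an exact sequence
$$0\to\mathrm H_1(K;M)\to\mathrm H_1(K,K';M)\to M\to M_\Pi\to0.$$
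If $\Pi$ has a nontrivial finite quotient $Q$, the module $M=\mathbb F_\ell[Q]$ shows that $\mu_\ell=1$. Otherwise every finite $M$ is constant and $\mathrm H_1(K;\mathbb F_\ell)=0$, so $\mu_\ell\ge2$.

Compute the variety $U$ of 1.4 with $d=2$, $b=1$ and the given $n\ge22$. By 3.2, $\mathrm{cd}_\ell(U)=2n-2$ if and only if $\Pi$ has a nontrivial finite quotient. $\square$

## 8. The case $\ell=p$

We prove 0.4. Here $k=\overline{\mathbb F}_p$.

**8.1. A sequence of pairs.** Fix two disjoint recursively enumerable sets $\Sigma_+,\Sigma_-\subset\mathbb N$ that no recursive set separates. Take a machine without the instruction (div), with two halting states $q_\pm$. We require that, started at $c=(j,0,\dots,0)$, it reaches $q_\pm$ when $j\in\Sigma_\pm$.

Let $R'$ be the ring of 4.2 with (R3) replaced by $r_{q_-}=0$. Let $I_j\subset R'$ be the two-sided ideal generated by
$$(r_{q_0}-1)x_1^j\varepsilon\qquad\text{and}\qquad z_1x_1^a\varepsilon\quad(1\le a\le j).$$
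Let $G_j$ be the quotient of $\mathrm{St}_4(R')$ by the relations $s_{12}(\rho)=1$, for $\rho$ in this finite list.

A finite presentation of $G_j$ is computable from $j$. Indeed, fix a finite presentation of $\mathrm{St}_4(R')$, with words representing the Steinberg generators attached to $1$ and to the generators of $R'$. The Steinberg relations then give a word for any $s_{12}(\rho)$.

Applying the explicit constructions of 5.3 and 6.1 to $G_j$ and $w=s_{12}(\varepsilon)$, we get a ring $\Lambda_j$ and a computable pair $(K_j,K_j')$. By (6.1.1), $\mathrm H_0$ and $\mathrm H_1$ of this pair vanish for every local system, finite or not. Its $\mathrm H_2$ is a right exact functor, which behaves as follows.

- *If $j\in\Sigma_-$, then $\mathrm H_2$ vanishes for every local system.* The induction (4.3.1) applies to $v=\varepsilon$ in the module $R'/I_j$. On reaching $q_-$ it gives $\varepsilon\in I_j$. By 5.1, $w=1$ in $G_j$. Hence $\Lambda_j=0$, and (6.1.1) is split surjective.
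- *If $j\in\Sigma_+$, then $\mathrm H_2(K_j,K_j';M)\neq0$ for some finite $\mathbb F_p$-local system $M$.* The module built from the run as in 4.3, with $\ell=p$, is an $R'/I_j$-module. So $w$ has order $p$ in a finite quotient of $G_j$. The proofs of 5.4 and 6.1 then give $\mu_p=2$.

Let $U$ be the variety 1.4 attached to $(K_j,K_j')$, with $d=3$, $b=2$ and $n=46$. Put $X_j=U\times\mathbb A^1$. We show that $\mathrm H^{n-2}(X_j,\mathbb F_p)$ is zero for $j\in\Sigma_-$ and nonzero for $j\in\Sigma_+$. An algorithm as in 0.4 would then separate these two sets.

**8.2. Vanishing.** We use the coherent case of Section 2. Every quasi-coherent sheaf on $U$ extends to $Y$. By 2.4 and (2.1.1), such sheaves have no cohomology in degrees $\ge n-2$, whatever $j$ is. If $j\in\Sigma_-$, they have none in degree $n-3$ either.

Let $\phi$ be the Frobenius and $t$ the coordinate on $\mathbb A^1$. The Artin–Schreier sequence gives
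$$\mathrm H^{n-2}(X_j,\mathbb F_p)=\operatorname{coker}\Big(1-\phi\ \text{ on }\ \bigoplus_{a\ge0}\mathrm H^{n-3}(U,\mathscr O)\,t^a\Big).\tag{8.2.1}$$
This is zero for $j\in\Sigma_-$.

**8.3. Non-vanishing.** Let $j\in\Sigma_+$. Let $\mathscr P=\mathscr O_Y^{1/p^\infty}$, a quasi-coherent sheaf on $Y$, and put $P=\mathrm H^n_E(Y,\mathscr P)$.

We first check that $P\ne0$. As $Y$ is a union of $N+1$ affine open sets and $N<n-1$, we have $P=\mathrm H^{n-1}(Y\smallsetminus E,\mathscr P)$. Now $Y\smallsetminus E$ is the complement of the origin in the $n$-dimensional affine variety $\kappa(Y)$. So $P$ is the colimit under Frobenius of the top local cohomology of $\kappa(Y)$ at the origin. For a system of parameters $a_1,\dots,a_n$, the class of $1/(a_1\cdots a_n)$ is nonzero, by the monomial theorem in characteristic $p$ ([Hochster 1973]). Its Frobenius images are classes of the same form. Hence $P\neq0$.

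Take $M$ as in 8.1, and $u,\mathscr L$ as in 3.3. Consider the quasi-coherent $\mathscr P$-module
$$\mathscr F=u_\star(\mathscr L\otimes_{\mathbb F_p}u^\star\mathscr P).$$
On each infinitesimal neighbourhood of $A_\sigma$, the map $u$ is an isomorphism and $\mathscr L$ is constant. The local system $M_0$ attached to $\mathscr F$ is therefore
$$\sigma\longmapsto M(\sigma)\otimes_{\mathbb F_p}\mathrm H^n_{A_\sigma}(Y,\mathscr P).$$

Apply 2.4 to $\mathscr P$, with the empty subcomplex in place of $K_j'$. It shows that the second factor has coinvariants $P$. So $M_0$ surjects onto $M\otimes P$. By right exactness, $\mathrm E^2_{2,0}$ surjects onto $\mathrm H_2(K_j,K_j';M)\otimes P\ne0$. As $\mathrm E^2_{0,1}=0$, this term survives, and $\mathrm H^{n-3}(U,\mathscr F)\neq0$.

Since $U$ is quasi-affine, $\mathscr F|_U$ is a quotient of a free $\mathscr P|_U$-module. By 8.2, the functor $\mathrm H^{n-3}(U,-)$ is right exact on quasi-coherent sheaves. Hence $\mathrm H^{n-3}(U,\mathscr P)\ne0$. In other words, there is $\xi\in\mathrm H^{n-3}(U,\mathscr O)$ with $\phi^i\xi\ne0$ for all $i\ge0$.

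If $\xi t=(1-\phi)\zeta$, the coefficient of $t^{p^i}$ in $\zeta$ must be $\phi^i\xi$ for every $i$. This is impossible, as $\zeta$ is a finite sum. So (8.2.1) is nonzero. $\square$

## 9. Questions

**9.1.** The dimensions $22$ and $62$ have not been optimized. For a surface or a threefold $X$, is $\mathrm{cd}_\ell(X)$ computable, and is it constant for large $\ell$?

**9.2.** For $\ell$ invertible, our examples rely on letting the sheaf vary. They leave open question 11.5.4 of [Madore and Orgogozo 2015], on computing the $\ell$-adic Betti numbers of an arbitrary variety in positive characteristic.

## Bibliography

### Abbreviations

- **[SGA 4]** M. Artin, A. Grothendieck, J.-L. Verdier, *Théorie des topos et cohomologie étale des schémas*, Lecture Notes in Math. 269, 270, 305.
- **[SGA 4½]** P. Deligne, *Cohomologie étale*, Lecture Notes in Math. 569.
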